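\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,a4wide}

\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\e}{\mathbf{e}}

\title{Irrationality of $p$-adic $L$-values\\ of almost all Dirichlet characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime number and $s\geq 2$ an integer. The Kubota-Leopoldt values at $s$ of a Dirichlet character $\chi$ and of its Galois conjugates form an element of $\Q(\chi)\otimes\Q_p$. We prove that this element is irrational, that is, outside $\Q(\chi)$, for $100\%$ of the primitive characters with $\chi(-1)=(-1)^{s-1}$, ordered by conductor. This holds for every $p$ and every $s$, whereas theorems of Ball-Rivoal type do not say at which integers $s$ the irrational values occur.

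We also obtain linear independence over $\Q$, and an effective irrationality measure whose exponent tends to the best possible one. The measure holds for the complex values too. The main step is to detect the Galois orbit of $\chi$ by a very short combination of Hurwitz zeta values.
\end{abstract}

\noindent{\bf MSC 2020:} 11J72 (Primary); 11J82, 11S40, 11M06, 11M35 (Secondary).

\bigskip

This paper deals with the arithmetic nature of the value of a Dirichlet $L$-function, complex or $p$-adic, at a prescribed integer $s\geq2$. We call such an integer \emph{non-critical} for the character $\chi$ if $\chi(-1)=(-1)^{s-1}$. For the other parity, the complex value is an algebraic multiple of $\pi^s$ and the $p$-adic value is zero. We first recall what is known in the non-critical case.

Ap\'ery \cite{Apery} proved that $\zeta(3)$ is irrational, and Ball and Rivoal \cite{BR} that infinitely many odd zeta values are. Their lower bound on the number of irrational values was improved in \cite{FSZ,LY,FLSZ}. Fischler \cite{Fischler} treated arbitrary characters: among the non-critical values $L(\chi,s)$ with $s\leq a$, at least $2^{(1-o(1))\log a/\log\log a}$ lie outside any given finite-dimensional $\Q$-vector space. None of these counting results applies to a prescribed $s$. Individual values have been reached one at a time, for instance $L(\chi_{-3},2)$ by Calegari, Dimitrov and Tang \cite{CDT} and $\zeta(5)$ by Fauzan \cite{Fauzan}. In December 2026, OpenAI announced a formal proof that the complex non-critical values are algebraically independent; see \cite[Input~4.4]{Xiang} for the statement. We make no use of it. That statement leaves two questions open: how well these numbers can be approximated, and what happens over $\Q_p$.

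Much less is known about $p$-adic values. At $s=1$ one has the theorem of Brumer \cite{Brumer}, but for $s\geq2$ even their non-vanishing is conjectural in general. Calegari \cite{Calegari} and Beukers \cite{Beukers} proved the irrationality of some values with $p$, $s$ and the conductor all small. Sprang \cite{Sprang} obtained an analogue of the Ball-Rivoal theorem, in which $s$ is again unspecified. We are not aware of any result that covers a positive proportion of characters, even for one pair $(p,s)$ with $s\geq2$. Our aim is to cover almost all characters, for every such pair.

\bigskip

Let $\chi$ be a primitive character of conductor $q$, and $E=\Q(\chi)$ the field generated by its values. As is customary for $L$-functions with coefficients in $E$, we regard the $L$-value at a place $v$ of $\Q$ as an element of $E\otimes_\Q\Q_v$:
\begin{equation}\label{eqdefL}
L_\infty(\chi,s)=\sum_{n=1}^\infty\chi(n)\otimes n^{-s},\qquad
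L_p(\chi,s)=\frac1{s-1}\lim_{r\to\infty}\frac1{qp^r}\sum_{\substack{1\leq n\leq qp^r\\ p\nmid n}}\chi(n)\otimes n^{1-s}.
\end{equation}
An element $\Lambda$ of $E\otimes\Q_v$ has one component $\Lambda^\sigma\in\C_v$ for each embedding $\sigma:E\to\C_v$, and we put $\|\Lambda\|_v=\max_\sigma|\Lambda^\sigma|_v$. The components of $L_\infty(\chi,s)$ are the numbers $L(\chi^\sigma,s)$. Those of $L_p(\chi,s)$ are the values at $s$ of the Kubota-Leopoldt $L$-functions of the characters $\chi^\sigma\omega_p^{1-s}$, where $\omega_p$ is the Teichm\"uller character. We say that $\Lambda$ is \emph{irrational} if $\Lambda\notin E$. In other words, its components are not the conjugates $\sigma(\alpha)$ of one number $\alpha\in E$.

The number of primitive characters of conductor at most $X$ has order of magnitude $X^2$. We say that \emph{almost all} of them have a property if the number of exceptions is $o(X^2)$ as $X\to\infty$. Throughout the paper we let
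$$\Psi=\Psi(X)=\exp\big((\log X)^{3/10}\big).$$

\begin{Th}\label{th1}
Almost all primitive characters $\chi$ of conductor at most $X$ have the following property. Let $p\leq\Psi$ be a prime, and $W\subset\Q_p$ a $\Q$-vector space of dimension at most $\Psi$. Then the values $L_p(\chi,s)$, where $s$ runs through all non-critical integers up to $\Psi$, are linearly independent over $\Q$ modulo $E\otimes W$.
\end{Th}

Taking $W=\Q$ gives the result stated in the abstract.

\begin{Cor}\label{cor1}
Let $p$ be a prime and $s\geq2$. Then $L_p(\chi,s)$ is irrational for almost all primitive characters $\chi$ such that $\chi(-1)=(-1)^{s-1}$.
\end{Cor}

Theorem \ref{th1} comes from an irrationality measure, which is valid at the archimedean place as well. Put $\kappa_\infty=0$, and $\kappa_p=1$ for a prime $p$.

\begin{Th}\label{th2}
Almost all primitive characters $\chi$ of conductor at most $X$ have the following property. Let $v$ be $\infty$ or a prime $p\leq\Psi$. Let $\Lambda$ be a linear combination of the values $L_v(\chi,s)$, with $s\leq\Psi$ non-critical, whose coefficients are rational and not all zero. Then there is an effectively computable $c>0$ such that
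$$\|A\Lambda-B\|_v\geq c\,\max(A,\|B\|_\infty)^{-\kappa_v-1/\Psi}$$
for every integer $A\geq1$ and every algebraic integer $B\in E$.
\end{Th}

By the box principle, this would be false without the term $1/\Psi$.

\bigskip

These theorems concern a character together with its conjugates. If $E$ has only one prime above $p$, then $E\otimes\Q_p$ is a field, and the irrationality of $\Lambda$ means that $\Lambda^\sigma\notin\sigma(E)$ for every $\sigma$. In general we can pass to individual $p$-adic numbers when $E$ has few primes above $p$. This is the case for most $p$, and it leads to the following result.

\begin{Th}\label{th3}
Consider the pairs $(\chi,p)$ formed by a primitive character of conductor at most $X$ and a prime $p\leq\Psi$. All but a proportion $o(1)$ of them have the following property. For every non-critical $s\leq\Psi$, the proportion of embeddings $\sigma:E\to\C_p$ such that $L_p(\chi,s)^\sigma\notin\sigma(E)$ is at least $\exp(-(\log\log X)^6)$.
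\end{Th}

One expects that every component of every non-critical value is transcendental, and we fall short of this. The method requires $\chi$ to have large order, so it says nothing about the trivial character or quadratic characters. For a fixed $p$, it does not show that a prescribed component is irrational, or even non-zero, when $E$ has several primes above $p$. On the other hand, the characters to which it applies are given by an explicit inequality (see Proposition \ref{propchar}).

\bigskip

Let us describe the proof when $q$ is prime and $\chi$ has order $q-1$. If the $L$-value is rational, then so is every combination of Hurwitz zeta values whose coefficients form a rational function of the residue class, lying in the span of the conjugates of $\chi$. This span contains a function supported on only $k=2^{\omega(q-1)}$ residues mod $q$, where $\omega(n)$ is the number of distinct prime factors of $n$. After multiplication by a suitable unit, these residues are represented by integers $u$ with $|u|\leq q^{1-1/k}$. We obtain an analytic function of $x$, built from Hurwitz zeta functions of the multiples $ux$, which takes rational values at $q$ points per unit length. The logarithms of the denominators are governed by $q^{1-1/k}$ instead of $q$, so an interpolation determinant gives a contradiction when $q^{1/k}$ is large enough. For most primes $q$, the number $k$ is about $(\log q)^{\log2}$. The argument succeeds because $\log2<1$, and the exponent $3/10$ is just below $1-\log2$.

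The idea that a large modulus can play the role of a large weight appears in the work of Lai and Li \cite{LaiLi} on the Chowla-Milnor conjecture. The closest earlier result we know is \cite{CM}, which bounds the dimension and the simultaneous approximation exponent for the whole family of complex Hurwitz values with given weight and denominator. The new point here is to isolate one Galois orbit of characters. Interpolation determinants are due to Laurent \cite{Laurent}. Our zero estimate is an analogue of Shidlovsky's lemma for difference equations. Like the one in \cite[\S5]{FLSZ}, it rests on the absence of rational solutions. The replacement of a small set of residues by small integers is the rectification principle of additive combinatorics.

In \S\ref{secdio} we prove an irrationality measure for short combinations of Hurwitz values. We apply it to a given character in \S\ref{secchar}. In \S\ref{secded} we show that the resulting criterion holds for almost all characters, and deduce the three theorems.

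\section{Diophantine construction}\label{secdio}

Characters play no role in this section, which is devoted to Proposition \ref{propdio}. We construct a rational matrix in \S\ref{subsecmat}, prove in \S\ref{subseczero} that it has maximal rank, and estimate a non-zero minor in \S\ref{subsecest}.

\subsection{Statement of the result}\label{subsecstat}

For $s\geq2$ let $\zeta_\infty(s,y)=\sum_{n\geq0}(y+n)^{-s}$, where $\operatorname{Re}y>0$. For $y\in\Q_p$ with $|y|_p>1$, let
\begin{equation}\label{eqhurwitz}
\zeta_p(s,y)=\frac1{s-1}\lim_{r\to\infty}\frac1{p^r}\sum_{n=0}^{p^r-1}(y+n)^{1-s}
=\frac1{s-1}\sum_{i=0}^\infty\binom{1-s}{i}\mathsf{B}_i\,y^{1-s-i}.
\end{equation}
Here the $\mathsf{B}_i$ are the Bernoulli numbers, which satisfy $|\mathsf{B}_i|_p\leq p$. Up to a Teichm\"uller factor, this is the usual $p$-adic Hurwitz zeta function (see \cite[\S11.2]{Cohen}). At every place $v$ we have
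\begin{equation}\label{eqdiff}
\zeta_v(s,y)-\zeta_v(s,y+1)=y^{-s}.
\end{equation}
For $y\in\Q$, we denote by $\langle y\rangle$ the element of $(0,1]$ congruent to $y$ mod $1$, and we put $\e(y)=\exp(2\pi iy)$.

We fix the following data.
\begin{itemize}
\item A place $v$, a prime $\ell\neq v$, and an integer $D\geq1$ prime to $\ell$. We put $T=\ell D$.
\item Integers $a\geq2$ and $\lambda_2,\ldots,\lambda_a$, with $\lambda_a\neq0$. We put
$$Z(y)=\sum_{s=2}^a\lambda_s\zeta_v(s,y),\qquad f(y)=Z(y)-Z(y+1)=\sum_{s=2}^a\lambda_sy^{-s}.$$
\item Positive integers $S$ and $U$, and a non-empty set $\calS$ of at most $S$ pairs $(u,\beta)$ with $u\in\Z$, $1\leq|u|\leq U$ and $\beta\in\frac1D\Z\cap(0,1]$. If $v=p$ we require $|\beta|_p>1$.
\item Integers $c(u,\beta)$ for $(u,\beta)\in\calS$. We put $c(u,\beta)=0$ for all other pairs.
\end{itemize}
Let $u_0$ be the least value of $|u|$ on $\calS$. We assume that
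\begin{equation}\label{eqnondeg}
\sum_\beta c(u_0,\beta)\e(\beta)+(-1)^{a-1}\sum_\beta c(-u_0,\beta)\e(-\beta)\neq0.
\end{equation}
The numbers to be studied are
$$\theta_j=\sum_{(u,\beta)\in\calS}c(u,\beta)\,Z\Big(\Big\langle\beta+\frac{uj}{\ell}\Big\rangle\Big)\in\Q_v,$$
for $j\in\Z$. They depend only on $j$ mod $\ell$.

\begin{Prop}\label{propdio}
Let $m\geq10^9$ be an integer such that
\begin{equation}\label{eqhyp}
30\,m^2aSU\log T\leq\ell,
\end{equation}
and put $\eta=m^{-1/3}$. There is an effectively computable $H_0$ with the following property. For any $H\geq H_0$ and any integers $A,B_0,\ldots,B_{\ell-1}$ with $1\leq A\leq H$ and $|B_j|\leq H$, we have
$$\max_{0\leq j<\ell}|A\theta_j-B_j|_v>H^{-\kappa_v-\eta}.$$
\end{Prop}

Until the end of \S\ref{secdio} we consider integers $A$, $B_j$ that violate this conclusion, and we aim at bounding $H$. We extend $(B_j)$ with period $\ell$, so that
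\begin{equation}\label{eqeps}
\varepsilon_j=B_j-A\theta_j\quad\mbox{satisfies}\quad|\varepsilon_j|_v\leq H^{-\kappa_v-\eta}\quad\mbox{for all }j\in\Z.
\end{equation}
The letter $C$ and the symbols $O(\cdot)$ stand for effective constants that depend only on the fixed data and on $m$. Note that \eqref{eqhyp} implies $U<\ell$ and $m<\ell$.

\subsection{Construction of the matrix}\label{subsecmat}

Let $n$ be a large integer, to be chosen in terms of $H$. We put
$$M=m\ell n,\qquad K=6Umn,\qquad F(z)=\sum_{(u,\beta)\in\calS}c(u,\beta)\,Z\Big(K+\beta+\frac{uz}{\ell}\Big).$$
For an integer $j$ with $0\leq j\leq3M$, each argument $y=K+\beta+uj/\ell$ lies in $(0,10Umn]$. Therefore \eqref{eqdiff} gives $F(j)=\theta_j-r_j$, where
\begin{equation}\label{eqrj}
r_j=\sum_{(u,\beta)\in\calS}c(u,\beta)\sum_{0\leq i<y-\langle y\rangle}f(\langle y\rangle+i)\in\Q.
\end{equation}
Since $\langle y\rangle\geq1/T$, the real absolute value of $r_j$ is at most $C$. We consider the rational numbers
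\begin{equation}\label{eqxj}
x_j=B_j-Ar_j=AF(j)+\varepsilon_j,
\end{equation}
and the matrix
$$\calM=\Big[\binom{j}{i}x_{j+b}\Big].$$
Its rows are indexed by $0\leq j\leq2M$, and its $M$ columns by the pairs $(b,i)$ with $0\leq b<m$ and $0\leq i<\ell n$.

\subsection{A zero estimate of Shidlovsky type}\label{subseczero}

By \eqref{eqdiff}, the difference $F(z+\ell)-F(z)$ is the rational function
\begin{equation}\label{eqrho}
\rho(z)=-\sum_{(u,\beta)\in\calS}c(u,\beta)\operatorname{sgn}(u)\sum_{i\in I_u}f\Big(K+\beta+i+\frac{uz}\ell\Big),
\end{equation}
where $I_u=\{0,\ldots,u-1\}$ if $u>0$, and $I_u=\{u,\ldots,-1\}$ if $u<0$. It vanishes at infinity, and its denominator has degree at most $aSU$. As $\varepsilon_j$ has period $\ell$, we have
\begin{equation}\label{eqrec}
x_{j+\ell}-x_j=A\rho(j)\quad\mbox{for }0\leq j\leq3M-\ell.
\end{equation}
This recurrence is the only property of the numbers $x_j$ used in the present subsection.

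\begin{Lem}\label{lemsum}
Let $\mu_0,\ldots,\mu_{m-1}\in\Q$ and $R\in\Q(z)$ satisfy $\sum_b\mu_b\rho(z+b)=R(z+\ell)-R(z)$. Then all $\mu_b$ are zero.
\end{Lem}

\begin{proof}
For $G\in\Q(z)$ let
$$\calR(G)=\sum_{z_0}\e(-u_0z_0/\ell)\cdot\big(\mbox{coefficient of $(z-z_0)^{-a}$ in the expansion of $G$ at $z_0$}\big),$$
where $z_0$ runs through the rational numbers such that $z_0/\ell$ has denominator prime to $\ell$. The linear form $\calR$ is invariant under $z\mapsto z+\ell$, so it vanishes on all differences $R(z+\ell)-R(z)$.

The poles of $\rho$ are among the points $-\ell(K+\beta+i)/u$. They all occur in the sum defining $\calR$, because $\ell\nmid uD$. If $b$ is an integer prime to $\ell$, no pole of $\rho(z+b)$ occurs in it, and therefore $\calR(\rho(z+b))=0$. On the other hand,
$$\calR(\rho)=-\lambda_a\ell^a\sum_{(u,\beta)\in\calS}c(u,\beta)\frac{\operatorname{sgn}(u)}{u^a}\sum_{i\in I_u}\e\Big(\frac{u_0(K+\beta+i)}u\Big).$$
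The inner sum is zero unless $u$ divides $u_0$. In that case $u=\pm u_0$ and the sum equals $u_0\e(\pm\beta)$. Hence $\calR(\rho)$ is the left hand side of \eqref{eqnondeg} multiplied by $-\lambda_a\ell^au_0^{1-a}$, and it is non-zero. Now replace $z$ with $z-b$ in the given identity and apply $\calR$. Since $m<\ell$, we obtain $\mu_b\calR(\rho)=0$.
\end{proof}

\begin{Lem}\label{lemrank}
If $n\geq3$ then $\calM$ has rank $M$.
\end{Lem}

\begin{proof}
Otherwise there are polynomials $P_0,\ldots,P_{m-1}\in\Q[z]$ of degree less than $\ell n$, not all zero, such that $\sum_bP_b(j)x_{j+b}=0$ for $0\leq j\leq2M$. Let $Q_1,\ldots,Q_r$ be a basis of their $\Q$-span, with pairwise distinct degrees. Write $P_b=\sum_i\mu_{i,b}Q_i$. The matrix $[\mu_{i,b}]$ has rank $r$, and $1\leq r\leq m$. We put
$$y_i(j)=\sum_b\mu_{i,b}x_{j+b},\qquad\rho_i(z)=A\sum_b\mu_{i,b}\rho(z+b),\qquad\rho_{i,k}(z)=\sum_{h=0}^{k-1}\rho_i(z+h\ell).$$
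By \eqref{eqrec}, the relation at the point $j+k\ell$ reads
\begin{equation}\label{eqsyst}
\sum_{i=1}^rQ_i(j+k\ell)\,y_i(j)+V_k(j)=0,\quad\mbox{where }V_k(z)=\sum_{i=1}^rQ_i(z+k\ell)\rho_{i,k}(z).
\end{equation}
It holds for $0\leq k\leq r$ and $0\leq j\leq2M-r\ell$. At each of these integers $j$, the rational function
$$\mathcal{W}(z)=\det\big[Q_1(z+k\ell),\ldots,Q_r(z+k\ell),V_k(z)\big]_{0\leq k\leq r}$$
must therefore vanish. The functions $\rho_{i,k}$ vanish at infinity and have a common denominator of degree at most $m^2aSU\leq\ell$. So the numerator of $\mathcal{W}$ has degree at most $(m+1)\ell n+\ell$. This is less than $2M-m\ell$, and we deduce that $\mathcal{W}=0$.

The matrix $[Q_i(z+k\ell)]_{0\leq k<r,\,1\leq i\leq r}$ is invertible over $\Q(z)$. Indeed, after replacing its rows with iterated differences, we see that the leading coefficient of its determinant is a non-zero multiple of the Vandermonde determinant of the degrees of the $Q_i$. The last column of $\mathcal{W}$ is thus a combination of the other ones: there are $R_1,\ldots,R_r\in\Q(z)$ such that
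$$\sum_{i=1}^rQ_i(z+k\ell)\big(R_i(z)+\rho_{i,k}(z)\big)=0\quad\mbox{for }0\leq k\leq r.$$
Subtract the equation of index $k+1$ at $z$ from the equation of index $k$ at $z+\ell$. Since $\rho_{i,k+1}(z)=\rho_i(z)+\rho_{i,k}(z+\ell)$, we find
$$\sum_{i=1}^rQ_i(z+(k+1)\ell)\big(R_i(z+\ell)-R_i(z)-\rho_i(z)\big)=0\quad\mbox{for }0\leq k<r.$$
The same invertibility now gives $\rho_1(z)=R_1(z+\ell)-R_1(z)$. As $A\neq0$ and the $\mu_{1,b}$ are not all zero, this contradicts Lemma \ref{lemsum}.
\end{proof}

From now on we denote by $\Delta$ a non-zero minor of $\calM$ of size $M$.

\subsection{Arithmetic and analytic estimates}\label{subsecest}

\begin{Lem}\label{lemden}
If $n\geq C$, there is a positive integer $\delta\leq\exp(M^2/m)$ such that $\delta\Delta\in\Z$.
\end{Lem}

\begin{proof}
Let $N=10Umn$ and $1\leq h\leq T$. We claim that
\begin{equation}\label{eqlcm}
\operatorname{lcm}(h,h+T,\ldots,h+(N-1)T)\leq T^{3N}.
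\end{equation}
The primes up to $N$ contribute at most $(TN)^{\pi(N)}$. This is at most $T^N$ for large $n$, by Chebyshev's bound and the fact that $T>10^9$. The contribution of the primes greater than $N$ divides
$$\frac{T^N}{N!}\prod_{i=0}^{N-1}(h+iT)=T^{2N}\binom{h/T+N-1}{N}.$$
This number is an integer: use the left hand side at primes dividing $T$, and the right hand side at the other ones. It is at most $T^{2N}$ because $h/T\leq1$. This proves \eqref{eqlcm}.

By \eqref{eqrj} and \eqref{eqlcm}, each $x_j$ has denominator at most $T^{3aSN}$. A row of $\calM$ involves only $m$ of these numbers. So it has a common denominator bounded by
$$T^{3aSNm}=\exp(30\,m^2aSUn\log T)\leq e^{\ell n}=e^{M/m},$$
using \eqref{eqhyp}. We take for $\delta$ the product of these denominators over the $M$ rows of $\Delta$.
\end{proof}

We now put
$$\Gamma=(14m)^{\ell n}=(14m)^{M/m},\qquad w=(1+\eta)\log H.$$
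For $z\in\C$ with $|z|\leq4M$ and for $i<\ell n$, we have
\begin{equation}\label{eqbinom}
\Big|\binom zi\Big|\leq\binom{4M+\ell n}{\ell n}\leq\big(e(4m+1)\big)^{\ell n}\leq\Gamma.
\end{equation}

\begin{Lem}\label{lemsmall}
Let $\Delta^*=|\Delta|$ if $v=\infty$, and $\Delta^*=|\Delta|\,|\Delta|_p$ if $v=p$. Then
$$\Delta^*\leq\Gamma^{2M}H^M\exp\big(w^2-wM+O(M\log M)\big).$$
\end{Lem}

\begin{proof}
We expand $\binom ziF(z+b)=\sum_{\nu\geq0}g_{b,i,\nu}z^\nu$, and first check that
\begin{equation}\label{eqtaylor}
|g_{b,i,\nu}\,j^\nu|_v\leq C\,\Gamma\,2^{-\nu}\quad\mbox{for all integers }0\leq j\leq2M.
\end{equation}
If $v=\infty$, the arguments of $Z$ in the definition of $F(z)$ have real part at least $1$ for $|z|\leq5M$. So $F$ is holomorphic and bounded by $C$ on this disk, and \eqref{eqtaylor} follows from \eqref{eqbinom} and Cauchy's inequality on the circle $|z|=4M$.

If $v=p$, then $u/\ell\in\Z_p$ and $|K+\beta+ub/\ell|_p\geq p$. By \eqref{eqhurwitz}, $F(z+b)$ is given on $\Z_p$ by a power series whose coefficient of $z^\nu$ has absolute value at most $Cp^{-\nu}\leq C2^{-\nu}$. Moreover $i!\binom zi$ belongs to $\Z[z]$ and has degree $i$, and $|i!|_p^{-1}\leq2^i$. Hence $|g_{b,i,\nu}|_p\leq C4^i2^{-\nu}$, which gives \eqref{eqtaylor}.

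By \eqref{eqxj}, the row of index $j$ in $\calM$ is the sum of the vectors $Aj^\nu(g_{b,i,\nu})_{b,i}$, for $\nu\geq0$, and of the error vector $\big(\binom ji\varepsilon_{j+b}\big)_{b,i}$. We expand $\Delta$ by multilinearity. Consider a term in which $M-k$ rows are error vectors, while the other rows have indices $\nu_1,\ldots,\nu_k$. It is zero unless these indices are pairwise distinct, and the sum of $2^{-\nu_1-\cdots-\nu_k}$ over all such choices is
$$k!\,2^{-k(k-1)/2}\prod_{h=1}^k(1-2^{-h})^{-1}\leq4\,k!\,2^{-k(k-1)/2}.$$
We have $|A|_v\leq H^{1-\kappa_v}$, and $|\varepsilon_j|_v\leq H^{1-\kappa_v}e^{-w}$ by \eqref{eqeps}. Bounding each determinant by $M!$ times the product of the norms of its rows, we obtain
$$|\Delta|_v\leq e^{O(M\log M)}\,\Gamma^MH^{(1-\kappa_v)M}\max_{0\leq k\leq M}2^{-k^2/2}e^{-w(M-k)}.$$
The maximum is at most $\exp(w^2-wM)$, since $wk-\frac12k^2\log2\leq w^2/(2\log2)\leq w^2$. This proves the lemma if $v=\infty$. If $v=p$, we multiply by the bound $|\Delta|\leq M!\,(C\Gamma H)^M$, which follows from \eqref{eqbinom} and $|x_j|\leq CH$.
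\end{proof}

We can now complete the proof of Proposition \ref{propdio}. Since $\delta\Delta$ is a non-zero integer, we have $\delta\Delta^*\geq1$ at every place. Let $\tau=(1+2\log(14m))/m$. Taking logarithms in Lemmas \ref{lemden} and \ref{lemsmall} and dividing by $M$, we get
$$\eta\log H=w-\log H\leq\tau M+\frac{w^2}M+O(\log M).$$
We choose $n=\lceil w/(m\ell\sqrt\tau)\rceil$, which is large if $H$ is. Then $M=w/\sqrt\tau+O(1)$. As $w\leq2\log H$, it follows that
$$\eta\log H\leq4\sqrt\tau\log H+O(\log\log H).$$
For $m\geq10^9$ we have $16(1+2\log(14m))<m^{1/3}$, that is, $4\sqrt\tau<\eta$. So $H$ is bounded by an effective constant, as required.

\section{An irrationality criterion for a given character}\label{secchar}

Let $\chi$ be a primitive character of conductor $q$ and order $d$, and let $v$ be a place of $\Q$. We put $T=q$ if $v=\infty$, and $T=\operatorname{lcm}(q,p)$ if $v=p$. Let $\ell\neq v$ be a prime such that $\ell\mid q$ and $\ell^2\nmid q$. We write $\chi=\chi_\ell\chi'$, with $\chi_\ell$ of conductor $\ell$ and $\chi'$ of conductor $q/\ell$, and we denote by $d'$ the order of $\chi'$. Finally we let
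\begin{equation}\label{eqkS}
k=2^{\omega(\ell-1)}\,\frac{(\ell-1)d'}{d},\qquad S=2^{\omega(d)}\,\frac{\varphi(T)}d.
\end{equation}

\begin{Prop}\label{propchar}
Let $a\geq2$ and $m\geq10^9$ be integers such that
\begin{equation}\label{eqcrit}
30\,m^2aS\log T\leq\ell^{1/k},
\end{equation}
and put $\eta=m^{-1/3}$. Let $\Lambda$ be a linear combination of the values $L_v(\chi,s)$, with $s\leq a$ non-critical, whose coefficients are rational and not all zero.
\begin{enumerate}
\item[$(i)$] There is an effectively computable $c_0>0$ such that $\|A\Lambda-B\|_v\geq c_0H^{-\kappa_v-\eta}$ for every integer $A\geq1$, every $B\in\calO_E$ and every $H\geq\max(A,\|B\|_\infty)$.
\item[$(ii)$] If $W\subset\Q_v$ is a $\Q$-vector space with $\dim W<m^{1/3}$, then $\Lambda\notin E\otimes W$.
\end{enumerate}
\end{Prop}

The proof has four steps. We put $D=T/\ell$ and regard $\chi$ as a character of
$$G=(\Z/T\Z)^*=(\Z/\ell\Z)^*\times(\Z/D\Z)^*.$$
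Splitting the sums \eqref{eqdefL} into residue classes mod $T$ gives
$$T^sL_v(\chi,s)=\sum_{h\in G}\chi(h)\otimes\zeta_v(s,\langle h/T\rangle).$$
We may multiply $\Lambda$ by a positive integer and decrease $a$. We may therefore assume that
\begin{equation}\label{eqLambda}
\Lambda=\sum_{h\in G}\chi(h)\otimes Z(\langle h/T\rangle),
\end{equation}
with $Z$ as in \S\ref{subsecstat}, $\lambda_a\neq0$ and $\chi(-1)=(-1)^{a-1}$.

\bigskip

\noindent{\bf Step 1:} A function of small support in the span of the conjugates of $\chi$.

\bigskip

For each prime $r\mid d$ we choose $\gamma_r\in G$ such that $\chi(\gamma_r)$ has order $r$. If $r\mid d'$, we take $\gamma_r\equiv1$ mod $\ell$. The other primes $r$ divide the order of $\chi_\ell$, hence they divide $\ell-1$. We define $c:G\to\Z$ by the following identity in the group ring:
$$\sum_{h\in G}c(h)[h]=\Big(\sum_{h\in\ker\chi}[h]\Big)\prod_{r\mid d}\big([1]-[\gamma_r]\big).$$
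The support of $c$ has at most $S$ elements. The image of $\ker\chi$ in $(\Z/\ell\Z)^*$ consists of the $h$ such that $\chi_\ell(h)^{d'}=1$, and it has index $d/d'$. So the support of $c$ meets at most $k$ residue classes mod $\ell$.

For a character $\psi$ of $G$, the Fourier coefficient $\sum_hc(h)\overline\psi(h)$ vanishes unless $\psi$ is trivial on $\ker\chi$ and $\psi(\gamma_r)\neq1$ for all $r$. These conditions mean that $\psi=\chi^i$ with $i$ prime to $d$. Fourier inversion therefore yields
\begin{equation}\label{eqtrace}
\varphi(T)\,c(h)=\Tr\big(\xi\chi(h)\big),\quad\mbox{with }\xi=\sum_{h\in G}c(h)\overline\chi(h)\in\calO_E\setminus\{0\}.
\end{equation}
Here $\Tr$ is the trace from $E$ to $\Q$, which we extend $\Q_v$-linearly to $E\otimes\Q_v$. In particular $c\neq0$, and $c(-h)=(-1)^{a-1}c(h)$.

\bigskip

\noindent{\bf Step 2:} Reduction to small multipliers.

\bigskip

Let $h_1,\ldots,h_{k'}$ be the classes mod $\ell$ that meet the support of $c$, so that $k'\leq k$. The vectors of $\Z^{k'}$ congruent mod $\ell$ to a multiple of $(h_1,\ldots,h_{k'})$ form a lattice of index $\ell^{k'-1}$. By Minkowski's theorem, it contains a non-zero vector whose coordinates are at most $U=\lfloor\ell^{1-1/k}\rfloor$ in absolute value. By \eqref{eqcrit} we have $U<\ell/2$. Hence there is an integer $t$ prime to $\ell$ such that every $h$ in the support of $c$ satisfies
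$$th\equiv u_h\bmod\ell\quad\mbox{for a unique integer $u_h$ with }1\leq|u_h|\leq U.$$
We let $\calS$ be the set of pairs $(u_h,\langle h/D\rangle)$. They are pairwise distinct, and we attach to them the coefficients $c(h)$. If $v=p$ then $p\mid D$, so that $|\langle h/D\rangle|_p>1$. Condition \eqref{eqhyp} follows from \eqref{eqcrit}.

Let us check \eqref{eqnondeg}. Let $h_0$ be the class of $t^{-1}u_0$ mod $\ell$. Since $u_{-h}=-u_h$ and $c(-h)=(-1)^{a-1}c(h)$, the left hand side of \eqref{eqnondeg} is twice
\begin{equation}\label{eqgauss}
\sum_{x\in(\Z/D\Z)^*}c\big((h_0,x)\big)\,\e(x/D).
\end{equation}
The function $x\mapsto c((h_0,x))$ takes integer values and is not identically zero. By \eqref{eqtrace} it can be written $\sum_\psi\alpha_\psi\psi$, where $\psi$ runs through the distinct conjugates of $\chi'$, regarded as characters mod $D$. Suppose that \eqref{eqgauss} is zero. Then so are its Galois conjugates, and we get
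$$\sum_\psi\alpha_\psi\,\mathfrak{g}(\psi)\,\overline\psi(y)=0\quad\mbox{for all }y\in(\Z/D\Z)^*,$$
where $\mathfrak{g}(\psi)$ is the Gauss sum mod $D$. Hence $\alpha_\psi\mathfrak{g}(\psi)=0$ for all $\psi$. But these Gauss sums are non-zero. Indeed, either $\psi$ is primitive, or $D=pD_0$ with $p\nmid D_0$ and $\psi$ is induced by a primitive character $\psi_0$ mod $D_0$; in the latter case $\mathfrak{g}(\psi)=-\psi_0(p)\mathfrak{g}(\psi_0)$. So all $\alpha_\psi$ vanish, a contradiction.

\bigskip

\noindent{\bf Step 3:} Proof of $(i)$.

\bigskip

For $j\in\Z$ let $b_j=\ell+tjD$. Then $h/D+u_hj/\ell\equiv hb_j/T$ mod $1$, so that the numbers of \S\ref{subsecstat} are $\theta_j=\sum_{h\in G}c(h)Z(\langle hb_j/T\rangle)$. We claim that
\begin{equation}\label{eqtheta}
\varphi(T)\,\theta_j=\Tr\big(\xi\,\overline\chi(b_j)\,\Lambda\big).
\end{equation}
If $\ell\nmid j$ then $b_j\in G$, and this follows from \eqref{eqLambda} and \eqref{eqtrace} by a change of variable. If $\ell\mid j$ then $\chi(b_j)=0$. In that case $\langle hb_j/T\rangle$ depends only on $h$ mod $D$, so $\theta_j=0$ by \eqref{eqtrace}, because $\chi_\ell$ is non-trivial.

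Given $A$, $B$ and $H$ as in $(i)$, consider the integers $\varphi(T)A$ and $B_j=\Tr(\xi\overline\chi(b_j)B)$. They are bounded by $C_1H$, where $C_1$ is an effective constant that we may take greater than $H_0$. By \eqref{eqtheta} we have
$$|\varphi(T)A\theta_j-B_j|_v\leq C_2\|A\Lambda-B\|_v$$
with $C_2$ effective. Proposition \ref{propdio}, applied with $C_1H$ in place of $H$, now gives $(i)$.

\bigskip

\noindent{\bf Step 4:} Proof of $(ii)$.

\bigskip

Suppose that $\Lambda\in E\otimes W$. After multiplying $\Lambda$ by a positive integer, we can write $\Lambda=\sum_{i=1}^re_i\otimes\alpha_i$ with $1\leq r<1/\eta$, $e_i\in\calO_E$, and $\alpha_i\in\R$ or $\alpha_i\in\Z_p$ according to the place. For arbitrarily large $H$ there are integers $1\leq A\leq H$ and $A_i=O(H)$ such that
$$|A\alpha_i-A_i|_v\leq H^{-\kappa_v-1/r}\quad\mbox{for }1\leq i\leq r.$$
If $v=\infty$ this is Dirichlet's theorem. If $v=p$, we take $H=p^{Nr/(r+1)}$ and apply Minkowski's theorem to the lattice of index $p^{Nr}$ in $\Z^{r+1}$ defined by $A\alpha_i\equiv A_i$ mod $p^N$. A non-zero solution bounded by $H$ has $A\neq0$, because $H<p^N$.

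With $B=\sum_iA_ie_i$ we obtain $\|A\Lambda-B\|_v=O(H^{-\kappa_v-1/r})$. As $1/r>\eta$, this contradicts $(i)$ for large $H$. Proposition \ref{propchar} is proved.

\begin{Rem}\label{remsafe}
Suppose that $q$ and $(q-1)/2$ are prime, and that $\chi$ has order greater than $2$. Then $k\leq8$ and $S\leq4p$, so \eqref{eqcrit} holds with $m=10^9$ once $q$ exceeds an explicit bound in terms of $p$ and $a$. If moreover $p$ is a primitive root mod $(q-1)/2$, then $E\otimes\Q_p$ is a field. In that case every Kubota-Leopoldt value $L_p(\chi,s)^\sigma$, with $s\leq a$ non-critical, lies outside $\sigma(E)$.
\end{Rem}

\section{Deduction of Theorems \ref{th1}, \ref{th2} and \ref{th3} from Proposition \ref{propchar}}\label{secded}

It remains to estimate the quantities \eqref{eqkS} for a typical character and, for Theorem \ref{th3}, the number of primes of $E$ above $p$. In this section $X\to\infty$ and $\calL=\log\log X$. The letters $\ell$, $r$, $r'$, $t$ denote primes, and $\Omega(n)$ is the number of prime factors of $n$ counted with multiplicity. An integer is called $y$-smooth if it has no prime factor greater than $y$.

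\subsection{The order of a typical character}\label{subsectyp}

The Brun-Titchmarsh inequality \cite[Theorem 6.6]{IK} and partial summation give, uniformly in $n\geq1$,
\begin{equation}\label{eqBT}
\sum_{\substack{\ell\leq X\\ \ell\equiv1\bmod n}}\frac1\ell\ll\frac{\calL}{\varphi(n)}.
\end{equation}
For fixed $\delta>0$ and $n\leq X^{\delta/2}$, they also show that the terms with $\ell>X^\delta$ contribute $O_\delta(1/\varphi(n))$. Summing \eqref{eqBT} over the prime powers $n\leq X$, we get
\begin{equation}\label{eqOmega}
\sum_{\ell\leq X}\frac{\Omega(\ell-1)}\ell\ll\calL^2.
\end{equation}
A factor $r$ of $\varphi(q)$ comes either from $r^2\mid q$ or from a prime $\ell\mid q$ with $\ell\equiv1$ mod $r$. So \eqref{eqBT} also implies, whether or not $r=r'$,
\begin{equation}\label{eqphi}
\#\{q\leq X:\ r\mid\varphi(q)\}\ll\frac{X\calL}r,\qquad\#\{q\leq X:\ rr'\mid\varphi(q)\}\ll\frac{X\calL^2}{rr'}.
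\end{equation}
By \eqref{eqphi} and \eqref{eqOmega}, all but $o(X)$ integers $q\leq X$ have the following two properties.
\begin{enumerate}
\item[(A)] If $r>\calL^3$ then $r^2$ divides neither $q$ nor $\varphi(q)$.
\item[(B)] We have $\Omega(\varphi(q))\leq\calL^3$.
\end{enumerate}
For (B), note that $\Omega(\varphi(q))\leq\Omega(q)+\sum_{\ell\mid q}\Omega(\ell-1)$, which has mean value $O(\calL^2)$.

We shall also use a theorem of Erd\H{o}s \cite{Erdos}: for any $\varepsilon>0$, the primes $\ell$ such that $\omega(\ell-1)>(1+\varepsilon)\log\log\ell$ have relative density zero.

\begin{Lem}\label{lemtyp}
For almost all primitive characters $\chi$ of conductor $q\leq X$, there is a prime $\ell$ dividing $q$ exactly once such that, with the notation of \S\ref{secchar},
$$\ell^{1/k}\geq\Psi^9\quad\mbox{and}\quad2^{\omega(d)}\varphi(q)/d\leq\exp(\calL^4).$$
\end{Lem}

\begin{proof}
Fix $\delta\in(0,1)$. It suffices to show that there are $O(\delta X^2)+o(X^2)$ exceptions, with an absolute constant in the first term. We may thus discard $O(\delta X)+o(X)$ moduli $q$, and then a proportion $o(1)$ of all characters to each remaining modulus.

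The logarithm of the largest $X^\delta$-smooth divisor of $q$ has mean value $O(\delta\log X)$. So we may assume that $q$ has a prime factor $\ell>X^\delta$, and that it satisfies (A) and (B). Then $\ell^2\nmid q$. Let $\ell^*$ be the largest $\calL^3$-smooth divisor of $\ell-1$. We may also assume that
\begin{equation}\label{eqell}
\omega(\ell-1)\leq1.001\,\calL\quad\mbox{and}\quad\ell^*\leq(\log X)^{0.001}.
\end{equation}
To see this, it is enough to check that the primes in $(X^\delta,X]$ that violate \eqref{eqell} have sum of reciprocals $o(1)$. For the first inequality this follows from Erd\H{o}s' theorem. For the second one it follows from
$$\sum_{X^\delta<\ell\leq X}\frac{\log\ell^*}\ell=\sum_{r\leq\calL^3}\sum_{i\geq1}\log r\sum_{\substack{X^\delta<\ell\leq X\\ \ell\equiv1\bmod r^i}}\frac1\ell\ll_\delta\log\calL,$$
in which the terms with $r^i>X^{\delta/2}$ are negligible by \eqref{eqBT}.

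Fix such a modulus $q$, and let $\lambda(q)$ be the exponent of $(\Z/q\Z)^*$. The proportion of characters mod $q$ whose order $d$ satisfies $r^i\mid\lambda(q)/d$ is at most $r^{-i}$. Using (B), the mean value of $\log(\lambda(q)/d)$ is therefore at most
$$\sum_{r\mid\varphi(q)}\frac{\log r}{r-1}\ll\log\calL.$$
The same bound holds for the mean value of $\log((\ell-1)/d_\ell)$, where $d_\ell$ is the order of $\chi_\ell$. After discarding a proportion $o(1)$ of the characters, both $\lambda(q)/d$ and $(\ell-1)/d_\ell$ are at most $(\log X)^{0.001}$.

The integer $\gcd(d_\ell,d')$ divides both $\ell-1$ and $\varphi(q/\ell)$. By (A) it is $\calL^3$-smooth, so it divides $\ell^*$. Since $d=\operatorname{lcm}(d_\ell,d')$, we obtain
$$k=2^{\omega(\ell-1)}\,\frac{\ell-1}{d_\ell}\,\gcd(d_\ell,d')\leq(\log X)^{1.001\log2+0.002}\leq(\log X)^{0.696}.$$
Hence $\ell^{1/k}\geq\exp(\delta(\log X)^{0.304})\geq\Psi^9$ for large $X$. Finally $\varphi(q)/\lambda(q)$ is $\calL^3$-smooth by (A), so that (B) yields
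$$2^{\omega(d)}\,\frac{\varphi(q)}d\leq2^{\calL^3}(\calL^3)^{\calL^3}\log X\leq\exp(\calL^4).\qedhere$$
\end{proof}

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}

Let $\chi$ and $\ell$ be as in Lemma \ref{lemtyp}, and let $v$ be $\infty$ or a prime $p\leq\Psi$. Then $\ell\neq v$, because $\ell\geq\Psi^9$. We take $a=\lfloor\Psi\rfloor$ and $m=\lceil8\Psi^3\rceil$. We have $T\leq X\Psi$ and $S\leq\Psi\exp(\calL^4)$, so that for large $X$
$$30\,m^2aS\log T\leq\Psi^9\leq\ell^{1/k}.$$
Proposition \ref{propchar} applies, and $m^{1/3}\geq2\Psi$. Part $(ii)$ gives Theorem \ref{th1}, and part $(i)$ gives Theorem \ref{th2}.

\subsection{Proof of Theorem \ref{th3}}

The field $E$ is contained in the field $\Q(\mu_{\varphi(q)})$ of $\varphi(q)$-th roots of unity. We bound the number of primes above $p$ in this larger field, using Linnik's device of applying the large sieve to a power of a character sum.

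\begin{Lem}\label{lemsplit}
For all but $o(X\pi(\Psi))$ pairs $(q,p)$ with $q\leq X$ and $p\leq\Psi$ prime, the field $\Q(\mu_{\varphi(q)})$ has at most $\exp(\calL^6)$ primes above $p$.
\end{Lem}

\begin{proof}
Let $R_0=(\log X)^{20}$. We call a prime $r\in(R_0,X]$ \emph{bad} if some non-trivial character $\psi$ mod $r$ satisfies $|\sum_{p\leq\Psi}\psi(p)|>\pi(\Psi)/\log X$. The large sieve inequality \cite[Theorem 7.13]{IK} implies
$$\sum_{r\leq R}\ \sum_{\substack{\psi\bmod r\\ \psi\neq1}}\Big|\sum_{n\leq N}\alpha_n\psi(n)\Big|^2\leq(N+R^2)\sum_{n\leq N}|\alpha_n|^2.$$
For $R_0\leq R\leq X$, we apply it to $(\sum_{p\leq\Psi}\psi(p))^u$ with $u=\lceil2\log R/\log\Psi\rceil\leq\log X$. Then $N=\Psi^u\geq R^2$ and $\sum|\alpha_n|^2\leq u!\,\pi(\Psi)^u$. For large $X$, the number of bad primes up to $R$ is thus at most
$$2\,u!\Big(\frac{\Psi\log^2X}{\pi(\Psi)}\Big)^u\leq(\log X)^{4u}\leq(\log X)^4R^{8\calL/\log\Psi}\leq R^{1/2}.$$
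So the bad primes have sum of reciprocals $O(R_0^{-1/2})$.

Write $\varphi(q)=N_1N_2$, where $N_1$ is the largest $R_0$-smooth divisor of $\varphi(q)$. We may assume (A) and (B), so that $N_2$ is squarefree and $N_1\leq R_0^{\calL^3}$. By \eqref{eqBT}, \eqref{eqOmega} and \eqref{eqphi}, the following properties also hold outside a set of $o(X)$ moduli.
\begin{itemize}
\item No bad prime divides $N_2$. The number of exceptions is $O(X\calL R_0^{-1/2})$.
\item No prime $t>R_0$ divides both $r-1$ and $r'-1$, for distinct prime factors $r$, $r'$ of $N_2$. The number of exceptions is $O(X\calL^4\sum_{t>R_0}t^{-2})$.
\item We have $\Omega(\varphi(N_2))\leq\calL^4$. Indeed $\sum_{r\mid\varphi(q)}\Omega(r-1)$ has mean value $O(\calL^3)$.
\end{itemize}
Fix such a $q$. There are at most $\calL^4$ pairs $(r,t)$ with $r\mid N_2$, $t\mid r-1$ and $t>R_0$. For each of them $r$ is not bad, so the proportion of primes $p\leq\Psi$ that are non-zero $t$-th powers mod $r$ is at most $1/t+1/\log X$. We discard all these primes $p$, together with those that divide $N_2$. They make up a proportion $o(1)$.

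For a remaining $p$, let $I$ be the index of the subgroup it generates in $(\Z/N_2\Z)^*$. For $t>R_0$, the $t$-primary part of this group is cyclic, and it is generated by the corresponding component of $p$. Hence $I$ is an $R_0$-smooth divisor of $\varphi(N_2)$, and $I\leq R_0^{\calL^4}$. The field $\Q(\mu_{N_2})$ has exactly $I$ primes above $p$. So $\Q(\mu_{\varphi(q)})$ has at most
$$N_1I\leq R_0^{\calL^3+\calL^4}\leq\exp(\calL^6)$$
primes above $p$.
\end{proof}

Now let $(\chi,p)$ satisfy the conclusions of Theorem \ref{th1} and Lemma \ref{lemsplit}. Let $g\leq\exp(\calL^6)$ be the number of primes of $E$ above $p$, and let $\Lambda=L_p(\chi,s)$ with $s\leq\Psi$ non-critical. All embeddings $\sigma:E\to\C_p$ have the same image $E'$, and $W=E'\cap\Q_p$ is the decomposition field of $p$, of degree $g$ over $\Q$.

Suppose that $\Lambda^\sigma\in E'$ for every $\sigma$. Then for each $x\in E$, the number $\Tr(x\Lambda)=\sum_\sigma\sigma(x)\Lambda^\sigma$ belongs to $E'\cap\Q_p=W$. Since the trace form is non-degenerate, it follows that $\Lambda\in E\otimes W$. This contradicts Theorem \ref{th1}, because $g\leq\Psi$ for large $X$.

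So $\Lambda^\sigma\notin E'$ for at least one $\sigma$. For $\gamma\in\operatorname{Gal}(\overline\Q_p/\Q_p)$ we have $\Lambda^{\gamma\sigma}=\gamma(\Lambda^\sigma)$, which is not in $E'$ either. The embeddings $\gamma\sigma$ make up a proportion $1/g$ of all embeddings, and Theorem \ref{th3} follows.

\end{document}
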